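\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{conj}{Conjecture}

\def\ccc{\mathbb{C}}
\def\rr{\mathbb{R}}
\def\oo{\mathbb{O}}
\def\tr{\mathrm{Tr}}
\def\ud{\mathrm{d}}
\def\pt{\partial}
\def\bpt{\overline{\partial}}
\def\ii{\sqrt{-1}}
\def\bt{\overline{\theta}}
\def\ima{\mathrm{Im}\,}
\def\so{\mathfrak{so}}
\def\frg{\mathfrak{g}}
\def\frk{\mathfrak{k}}
\def\frp{\mathfrak{p}}

\title[The Strominger System on the Complex 7-Sphere]{\textbf{The Strominger System on Quotients of the Complex 7-Sphere and a Counterexample to the Constant Holomorphic Sectional Curvature Conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

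\section{Introduction}

The equations found by Strominger \cite{Str86} describe supersymmetric compactifications of the heterotic string in the presence of torsion. Li and Yau \cite{LY05} solved them on K\"ahler Calabi-Yau threefolds by a perturbation argument, and Fu and Yau \cite{FuY08} gave the first solutions on compact manifolds without K\"ahler metrics. Later compact examples can be found in \cite{OUV17} and \cite{FHP21}.

We use the system in arbitrary dimension, as it is set up by Fei and Yau \cite{FY15}. The data are a complex $n$-fold $X$ with a holomorphic volume form $\Omega$, a Hermitian metric $g$ with fundamental form $\omega$, and a holomorphic Hermitian bundle $E$ with Chern curvature $F$. One also chooses a Hermitian connection on the tangent bundle, with curvature $R$. The equations are
\begin{gather}
\label{hym}F\wedge\omega^{n-1}=0,\qquad F^{2,0}=F^{0,2}=0,\\
\label{ac}\ii\pt\bpt\omega=\frac{\alpha'}{4}\left(\tr\,R\wedge R-\tr\,F\wedge F\right),\\
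\label{cb}\ud\left(\|\Omega\|_\omega\,\omega^{n-1}\right)=0.
\end{gather}
The physical sign is $\alpha'>0$. The standard choice of connection is the Chern connection, and one would also like $R$ to satisfy (\ref{hym}). For threefolds, this last condition is what makes a solution satisfy the equations of motion \cite{Iva10}.

Because of its role in conifold transitions, a basic space to examine is the smoothing of the conifold, that is, the complex sphere
\[Q^n=\{z\in\ccc^{n+1}:z_0^2+\dots+z_n^2=1\}.\]
For $n=3$ it is the group $SL_2\ccc$. Biswas and Mukherjee \cite{BM13} proposed to solve the system on its compact quotients with an invariant metric, the Chern connection and a flat bundle $E$. Andreas and Garcia-Fernandez \cite{AGF14} showed that this cannot work, since the Chern connection of such a metric is flat. Fei and Yau \cite{FY15} then obtained solutions by moving to other connections on Gauduchon's canonical line \cite{Gau97}.

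This flatness is characteristic of groups. By a theorem of Boothby \cite{Boo58}, the universal cover of a compact Chern flat manifold is a complex Lie group. It has long been expected that much less than flatness should force the same conclusion. Write $H(v)=R(v,\bar v,v,\bar v)/|v|^4$ for the holomorphic sectional curvature of the Chern connection. The following conjecture grew out of the work of Balas and Gauduchon \cite{Bal85,BG85}; we quote it in the form given in \cite{CZ26}.

\begin{conj}
Suppose that $H$ is equal to a constant $c$ on a compact Hermitian manifold. If $c\neq0$ then the metric is K\"ahler, and if $c=0$ then it is Chern flat.
\end{conj}

The conjecture holds for surfaces \cite{BG85,ADM96}. It was recently established for threefolds: the case $c\neq0$ is due to Qin and Tian (see \cite{CZ26}), and the case $c=0$ to Chen and Li \cite{CL26} for balanced metrics and to Chen and Zheng \cite{CZ26} in general. In higher dimensions it has been verified for special classes, such as nilmanifolds \cite{LZ22} and locally conformally K\"ahler manifolds with $c\le0$ \cite{CCN21}. It is listed in \cite{CL26} as open even for balanced metrics.

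In this paper we replace the quaternions, which underlie $Q^3=SL_2\ccc$, by the octonions. If $e_1,\dots,e_7$ are the imaginary units, the formula
\begin{equation}\label{metric}
g=2\,|z\wedge\ud z|^2-\sum_{i=1}^7|\langle e_iz,\ud z\rangle|^2
\end{equation}
defines a balanced metric on $Q^7$ which descends to compact quotients $X$. Its Chern curvature turns out to be twice the $G_2$-invariant 4-form. There are two consequences.

First, $H$ vanishes identically on $X$, although $X$ carries no Chern flat metric whatsoever. Hence \emph{the conjecture is false in every dimension $n\geq7$}, even for balanced manifolds with trivial canonical bundle (Theorem \ref{main}). Second, \emph{the ansatz of Biswas and Mukherjee succeeds on $X$}. The metric (\ref{metric}), its Chern connection and any flat Hermitian bundle solve the Strominger system with $\alpha'>0$, and $R$ is Hermitian-Yang-Mills (Theorem \ref{strom}). No other connection on the canonical line gives such a solution.

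The compact quotients of $Q^7$ were discovered by Kobayashi and Yoshino \cite{KY05} in their study of Clifford-Klein forms. The closest precedent for our metric is the complete non-flat metric $|\ud z|^2+|z\wedge\ud z|^2$ on $\ccc^n$, which has $H=0$ and appears in Chen, Chen and Nie \cite{CCN21}. It is a sum of squares and has no compact quotient. The minus sign in (\ref{metric}) is what makes a cocompact group of isometries possible. We do not settle the conjecture for $c\neq0$ or in dimensions $4$, $5$ and $6$. Our solutions are seven-dimensional, so they leave open the question of non-invariant solutions with the Chern connection on quotients of $SL_2\ccc$.

Section 2 recalls what we need about the octonions and constructs $X$. In Section 3 we compute the curvature of (\ref{metric}) and disprove the conjecture. Section 4 treats the Strominger system with flat $E$ along the whole canonical line, and Section 5 adds non-flat bundles.

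\section{The Octonions and the Complex 7-Sphere}

Let $\oo$ be the octonions with their inner product $\langle\,,\rangle$, and let $e_1,\dots,e_7$ be an orthonormal basis of $\ima\oo$. Latin indices run from 1 to 7 and are summed when repeated. All multilinear operations are extended \emph{complex multilinearly} to $\ccc^8=\oo\otimes\ccc$ and $\ccc^7=\ima\oo\otimes\ccc$. A bar always means complex conjugation, never octonionic conjugation.

For imaginary $a$ and $b$ we have $ab=-\langle a,b\rangle+a\times b$. The form $\varphi(a,b,c)=\langle a\times b,c\rangle$ is alternating, and
\[\langle a\times b,a\times b\rangle=\langle a,a\rangle\langle b,b\rangle-\langle a,b\rangle^2.\]
Define $\psi$ by
\begin{equation}\label{psi}
\langle a\times b,c\times d\rangle=\langle a,c\rangle\langle b,d\rangle-\langle a,d\rangle\langle b,c\rangle+\psi(a,b,c,d).
\end{equation}

\begin{prop}\label{ident}
The form $\psi$ is alternating, and
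\begin{gather*}
\varphi_{ikl}\varphi_{jkl}=6\delta_{ij},\qquad\psi_{ijkl}\varphi_{klm}=4\varphi_{ijm},\\
\psi_{ijkl}\psi_{abkl}=2\psi_{ijab}+4(\delta_{ia}\delta_{jb}-\delta_{ib}\delta_{ja}).
\end{gather*}
As an operator on $\Lambda^2\rr^7$, $\psi$ is invertible.
\end{prop}
\begin{proof}
Polarizing the formula for $\langle a\times b,a\times b\rangle$ in $b$ gives $\psi(a,b,a,d)=0$. Since $\psi$ is skew in each of its two pairs of arguments, it is alternating. The first identity is the polarization of $\sum_k|a\times e_k|^2=6|a|^2$. It says that the cross product $m:\Lambda^2\rr^7\to\rr^7$ satisfies $mm^*=3$. By (\ref{psi}) we have $\psi=m^*m-1$. Therefore $\psi m^*=2m^*$ and $\psi^2=\psi+2$, which are the other two identities. The last relation also shows that $\psi$ is invertible.
\end{proof}

For imaginary $a$, let $L_a$ be left multiplication by $a$, and put $L_i=L_{e_i}$. Let $C_a$ be the operator that kills $1$ and acts on imaginary elements by $x\mapsto a\times x$. We use the following standard facts; see \cite{Har90}.
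\begin{enumerate}
\item Each $L_a$ is skew-symmetric, and $L_aL_b+L_bL_a=-2\langle a,b\rangle$.
\item The span $\frk$ of the $L_iL_j$ with $i\neq j$ is the Lie algebra of a subgroup $K\cong Spin(7)$ of $SO(8)$. This group is transitive on the unit sphere, and the stabilizer of $1$ is $G_2=\mathrm{Aut}(\oo)$.
\item The group $G_2$ acts irreducibly on $\ccc^7$, and $\so(7)=\frg_2\oplus\{C_a:a\in\ima\oo\}$.
\end{enumerate}

A product of one, two, three or four distinct $L_i$'s anticommutes with some $L_j$, so it has trace zero. Hence the 28 matrices $L_i$ and $L_iL_j$ $(i<j)$ form a basis of $\so(8)$ which is orthogonal for the trace form. Set
\[\frp=\{\ii L_a:a\in\ima\oo\},\qquad\frg=\frk\oplus\frp.\]
The Clifford relations give $[\frk,\frp]\subset\frp$ and $[\frp,\frp]\subset\frk$. Thus $\frg$ is a real form of $\so(8,\ccc)$, isomorphic to $\so(7,1)$. Its elements in $\frk$ are skew-Hermitian and those in $\frp$ are Hermitian. Let $G\subset SO(8,\ccc)$ be the corresponding connected group. It is closed and semisimple, with Cartan decomposition $G=\exp(\frp)K$.

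The group $G$ acts holomorphically on $Q=Q^7=\{z\in\ccc^8:\langle z,z\rangle=1\}$. The next statement is due to Kobayashi and Yoshino \cite{KY05}. We include its short proof.

\begin{prop}\label{trans}
The action of $G$ on $Q$ is transitive, and the stabilizer of $1$ is $G_2$.
\end{prop}
\begin{proof}
Separating real and imaginary parts, we can write any point of $Q$ as
\[z=\cosh r\cdot x+\ii\sinh r\cdot y\]
with $x,y\in\oo$ orthonormal. The map $a\mapsto ax$ is an isometry from $\ima\oo$ onto $x^\perp$, so $y=ax$ for an imaginary unit $a$. Since $(\ii L_a)^2=1$, we get $z=\exp(\ii rL_a)x$. Also $x\in K\cdot1$, which proves transitivity.

Suppose that $\exp(\ii rL_a)k$ fixes $1$, where $k\in K$ and $|a|=1$. Taking imaginary parts gives $\sinh r=0$. So this element lies in $K$, and hence in $G_2$.
\end{proof}

The same description shows that $Q$ is diffeomorphic to $TS^7$ and has the homotopy type of $S^7$. By Borel's theorem \cite{Bor63}, a connected linear semisimple Lie group contains a torsion-free cocompact discrete subgroup. Fix such a subgroup $\Gamma\subset G$. As $G_2$ is compact, $\Gamma$ acts freely and properly discontinuously on $Q=G/G_2$.

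\begin{dfn}
We denote by $X$ the compact complex $7$-fold $\Gamma\backslash Q$.
\end{dfn}

Contracting $\ud z_0\wedge\dots\wedge\ud z_7$ with the Euler vector field and restricting to $Q$ gives a nowhere vanishing holomorphic $7$-form $\Omega$. It is invariant under $SO(8,\ccc)$, so it trivializes the canonical bundle of $X$.

\section{The Invariant Metric and Its Chern Curvature}

We identify $\Lambda^2\ccc^8$ with $\so(8,\ccc)$ through $(x\wedge y)v=\langle x,v\rangle y-\langle y,v\rangle x$. The invariant bilinear form $(A,B)=-\frac12\tr(AB)$ satisfies
\begin{gather*}
(u\wedge v,x\wedge y)=\langle u,x\rangle\langle v,y\rangle-\langle u,y\rangle\langle v,x\rangle,\\
(L_i,x\wedge y)=\langle e_ix,y\rangle,\qquad(L_i,L_j)=4\delta_{ij}.
\end{gather*}
Let $\sigma$ be the conjugation of $\so(8,\ccc)$ with respect to the real form $\frg$. It is antilinear, it fixes $\frk$, and it sends $L_i$ to $-L_i$. Therefore
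\begin{equation}\label{sigma}
\sigma(A)=\bar A-\tfrac12(\bar A,L_i)L_i.
\end{equation}
Since the adjoint action of $G$ commutes with $\sigma$, the Hermitian form
\[h(A,B)=2(A,\sigma B)=2(A,\bar B)-(A,L_i)\overline{(B,L_i)}\]
is $G$-invariant. It is indefinite, of signature $(21,7)$.

The holomorphic tangent space of $Q$ at $z$ is $\{v:\langle z,v\rangle=0\}$. On it we define
\[g(v,w)=h(z\wedge v,z\wedge w).\]
This is exactly (\ref{metric}), and it is $G$-invariant.

At the point $z=1$ the tangent space is $\ccc^7$. For $u,v,x,y\in\ccc^7$ we have $(L_i,1\wedge v)=\langle e_i,v\rangle$ and $(L_i,u\wedge v)=\langle e_i,u\times v\rangle$. Together with (\ref{psi}), this gives
\begin{align}
\label{h1}h(1\wedge v,1\wedge y)&=\langle v,\bar y\rangle,\\
\label{h2}h(u\wedge v,1\wedge y)&=-\langle u\times v,\bar y\rangle,\\
\label{h3}h(u\wedge v,x\wedge y)&=(u\wedge v,\bar x\wedge\bar y)-\psi(u,v,\bar x,\bar y).
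\end{align}

\begin{prop}\label{bal}
The form $g$ is a Hermitian metric on $Q$ and descends to $X$. It is balanced, and $\|\Omega\|_\omega$ is constant.
\end{prop}
\begin{proof}
By (\ref{h1}), $g$ is positive definite at $1$, with unitary basis $e_1,\dots,e_7$. By Proposition \ref{trans} it is positive definite everywhere, and the invariant function $\|\Omega\|_\omega$ is constant. The Hodge dual of $\ud\omega^6$ is a $G$-invariant 1-form. It vanishes because $G_2$ fixes no nonzero vector in $\ccc^7$.
\end{proof}

The tensors $\times$, $\varphi$ and $\psi$ on $\ccc^7$ are $G_2$-invariant. They extend to smooth $G$-invariant tensors on $Q$, which we denote by the same symbols. Let $D$ be the holomorphic connection on $TQ$ obtained by differentiating in $\ccc^8$ and projecting along $z$. It is torsion-free. Let $\nabla$ be the Chern connection of $g$, with torsion $T$ and curvature $R$. Our convention is $R(u,\bar x,v,\bar y)=g(R(u,\bar x)v,y)$.

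\begin{prop}\label{curv}
For $(1,0)$ vector fields $U$ and $V$,
\[\nabla_UV=D_UV-U\times V,\qquad T(U,V)=-2\,U\times V.\]
At the point $1$, the curvature is
\begin{equation}\label{R}
R(u,\bar x,v,\bar y)=2\psi(u,v,\bar x,\bar y).
\end{equation}
\end{prop}
\begin{proof}
The form $h$ is positive definite on $z\wedge T_zQ$. So each $A\in\Lambda^2\ccc^8$ splits $h$-orthogonally as $A^\top+A^\perp$, with $A^\top\in z\wedge T_zQ$.

Take local holomorphic coordinates on $Q$ and put $s_k=z\wedge\pt_kz$. These are holomorphic functions with values in $\Lambda^2\ccc^8$, and $g_{k\bar l}=h(s_k,s_l)$. Hence
\[g(\nabla_{\pt_i}\pt_k,\pt_l)=\pt_ig_{k\bar l}=h(\pt_is_k,s_l),\]
which means that $z\wedge\nabla_{\pt_i}\pt_k=(\pt_is_k)^\top$. It follows that
\[R_{i\bar\jmath k\bar l}=-\pt_i\pt_{\bar\jmath}g_{k\bar l}+g(\nabla_{\pt_i}\pt_k,\nabla_{\pt_j}\pt_l)=-h\big((\pt_is_k)^\perp,(\pt_js_l)^\perp\big).\]
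Now
\[\pt_is_k=\pt_iz\wedge\pt_kz+z\wedge D_{\pt_i}\pt_k,\]
and the second term lies in $z\wedge T_zQ$. We conclude that
\begin{gather}
\notag z\wedge(\nabla_UV-D_UV)=(U\wedge V)^\top,\\
\label{gauss}R(u,\bar x,v,\bar y)=-h\big((u\wedge v)^\perp,(x\wedge y)^\perp\big).
\end{gather}

At $z=1$, equations (\ref{h1}) and (\ref{h2}) show that $(u\wedge v)^\top=-1\wedge(u\times v)$. This gives the formulas for $\nabla$ and $T$ at $1$, and everywhere by invariance. Finally, (\ref{gauss}) becomes
\[R(u,\bar x,v,\bar y)=-h(u\wedge v,x\wedge y)+\langle u\times v,\bar x\times\bar y\rangle,\]
which equals $2\psi(u,v,\bar x,\bar y)$ by (\ref{psi}) and (\ref{h3}).
\end{proof}

The conjecture can now be tested on $X$.

\begin{thm}\label{main}
For every $n\geq7$ there is a compact balanced Hermitian $n$-fold with trivial canonical bundle such that:
\begin{enumerate}
\item its Chern holomorphic sectional curvature and all its Chern-Ricci curvatures vanish identically;
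\item its Chern curvature tensor vanishes nowhere;
\item the underlying complex manifold admits no Chern flat metric.
\end{enumerate}
In particular, the constant holomorphic sectional curvature conjecture is false for $c=0$ in all dimensions $n\geq7$.
\end{thm}
\begin{proof}
Consider first $(X,g)$. Since $\psi$ is alternating, (\ref{R}) gives
\[R(v,\bar v,v,\bar v)=2\psi(v,v,\bar v,\bar v)=0.\]
In the unitary basis $e_i$ we have $R_{i\bar\jmath k\bar l}=2\psi_{ikjl}$, so every trace of $R$ is zero. On the other hand, $\psi\neq0$ by Proposition \ref{ident}. Thus (1) and (2) hold at the point $1$, and by homogeneity they hold everywhere.

For general $n$, take the product of $X$ with a flat complex torus of dimension $n-7$. The product metric is balanced and its curvature is pulled back from $X$, so (1) and (2) persist.

The universal cover of this product is $Q\times\ccc^{n-7}$, which is homotopy equivalent to $S^7$. If there were a Chern flat metric, this cover would be a Lie group by Boothby's theorem \cite{Boo58}. A simply connected Lie group retracts onto a maximal compact subgroup, which is trivial or semisimple. So it is either contractible or has $\pi_3\neq0$. Neither is true of $S^7$, and (3) follows.
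\end{proof}

The curvature is in fact as far from zero as the structure of $Q$ allows.

\begin{cor}\label{hol}
The holonomy group of the Chern connection of $(X,g)$ is $SO(7)\subset SU(7)$.
\end{cor}
\begin{proof}
The connection $D$ preserves the holomorphic quadratic form $\langle\ud z,\ud z\rangle$. So does $\nabla$, because $C_u$ is skew-symmetric. The form $\Omega$ is holomorphic of constant norm, hence $\nabla$-parallel. The holonomy group therefore lies in $U(7)\cap SO(7,\ccc)=SO(7)$. Its complexified Lie algebra contains the operators $R(e_i,\bar e_j)$, whose matrices are $(-2\psi_{ijkl})_{k,l}$. These span $\so(7,\ccc)$, since $\psi$ is invertible on $\Lambda^2$.
\end{proof}

\begin{rmk}
The vanishing of $H$ is already visible in (\ref{gauss}), because $v\wedge v=0$. Geometrically, the angular momentum $z\wedge\dot z$ is constant along each complex great circle, so these curves are flat and totally geodesic. This works for any Hermitian form on $\Lambda^2\ccc^{n+1}$ that induces a metric on $Q^n$. The octonions are needed only to find one that is invariant under a cocompact group.
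\end{rmk}

\begin{rmk}
Apply formula (\ref{metric}) to the quaternions instead. Then
\[2|z\wedge\ud z|^2=\sum_{i=1}^3|\langle e_iz,\ud z\rangle|^2+\sum_{i=1}^3|\langle ze_i,\ud z\rangle|^2,\]
so $g=|z^{-1}\ud z|^2$ is the left-invariant metric on $SL_2\ccc$ used in \cite{FY15}. It is Chern flat, in agreement with the fact that $\psi=0$ for an associative algebra. The situation is analogous to the theorem of Cartan and Schouten \cite{CS26} on absolute parallelisms, where $S^7$ appears as the exception next to the compact Lie groups.
\end{rmk}

\section{Solutions with Flat Gauge Bundle}

Throughout this section $E$ is the flat Hermitian bundle given by an arbitrary unitary representation of $\Gamma$. Then (\ref{hym}) holds trivially, and (\ref{cb}) holds by Proposition \ref{bal}. It remains to compare the two sides of (\ref{ac}).

Let $\gamma$ be a local section of $G\to Q$, so that $z=\gamma\cdot1$. The vectors $\gamma e_i$ form a unitary frame in which $\varphi$ and $\psi$ have their standard components. Let $\theta^i$ be the dual coframe. We omit wedge signs between these 1-forms, and we write
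\[\omega=\ii\,\theta^i\bt{}^i,\qquad\Psi=\psi_{ikjl}\,\theta^i\theta^k\bt{}^j\bt{}^l.\]
Note that $\omega^2=\theta^i\theta^k\bt{}^i\bt{}^k$.

\begin{prop}\label{ddbar}
$\ii\pt\bpt\omega=2\omega^2-\Psi$.
\end{prop}
\begin{proof}
Choose a basis $\epsilon_A$ of $\Lambda^2\ccc^8$ and write $z\wedge\ud z=\sum\lambda^A\otimes\epsilon_A$, where the $\lambda^A$ are holomorphic 1-forms. Then $\omega=\ii\sum h(\epsilon_A,\epsilon_B)\lambda^A\wedge\bar\lambda^B$, and so
\[\ii\pt\bpt\omega=\sum h(\epsilon_A,\epsilon_B)\,\ud\lambda^A\wedge\ud\bar\lambda^B.\]
By invariance it suffices to compute at $z=1$. There $\sum\ud\lambda^A\otimes\epsilon_A=\theta^i\theta^k\otimes(e_i\wedge e_k)$, and (\ref{h3}) gives
\[\ii\pt\bpt\omega=(\delta_{ij}\delta_{kl}-\delta_{il}\delta_{kj}-\psi_{ikjl})\,\theta^i\theta^k\bt{}^j\bt{}^l=2\omega^2-\Psi.\qedhere\]
\end{proof}

\begin{prop}\label{trRR}
For the Chern connection, $\tr\,R\wedge R=16\omega^2-8\Psi$.
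\end{prop}
\begin{proof}
By (\ref{R}), the curvature matrix is
\begin{equation}\label{Rmat}
R^l_k=-2\psi_{ijkl}\,\theta^i\bt{}^j.
\end{equation}
Using Proposition \ref{ident}, we find
\begin{align*}
R^l_k\wedge R^k_l&=-4\psi_{ijkl}\psi_{abkl}\,\theta^i\bt{}^j\theta^a\bt{}^b\\
&=\big(8\psi_{ijab}+16(\delta_{ia}\delta_{jb}-\delta_{ib}\delta_{ja})\big)\,\theta^i\theta^a\bt{}^j\bt{}^b\\
&=-8\Psi+16\omega^2.\qedhere
\end{align*}
\end{proof}

The invariant forms $\omega^2$ and $\Psi$ are linearly independent, yet they occur in the same ratio in both propositions. This yields our second main result.

\begin{thm}\label{strom}
Let $E$ be any flat Hermitian bundle on $X=\Gamma\backslash Q^7$. The metric (\ref{metric}) solves the Strominger system (\ref{hym})--(\ref{cb}) with the Chern connection and $\alpha'=1/2$. The curvature $R$ also satisfies the Hermitian-Yang-Mills equation. The manifold $X$ admits no K\"ahler metric.
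\end{thm}
\begin{proof}
Propositions \ref{ddbar} and \ref{trRR} give $\tr\,R\wedge R=8\ii\pt\bpt\omega$, which is (\ref{ac}) with $\alpha'=1/2$. The form $R$ has type $(1,1)$, and $R\wedge\omega^6=0$ because $\psi_{iikl}=0$.

For the last assertion, note that $\ii\pt\bpt(\omega^5)$ is an invariant $(6,6)$-form. Since $G_2$ acts irreducibly on $\ccc^7$, it equals $\kappa\,\omega^6$ for a constant $\kappa$. The traces of $\psi$ vanish, so $\Psi\wedge\omega^5=0$. Therefore
\[\kappa\int_X\omega^7=\int_X\omega^5\wedge\ii\pt\bpt\omega=2\int_X\omega^7,\]
and $\kappa=2$. If $\eta$ were a K\"ahler form, Stokes' theorem would give
\[0<2\int_X\eta\wedge\omega^6=\int_X\eta\wedge\ii\pt\bpt(\omega^5)=0.\qedhere\]
\end{proof}

Multiplying $\omega$ by a positive constant does not change $R$, so every value $\alpha'>0$ is attained.

We now turn to the rest of the canonical line \cite{Gau97}. Let $\tau$ be the endomorphism-valued $(1,0)$-form $u\mapsto T(u,\cdot)$. The line consists of the connections
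\[\nabla^t=\nabla+\frac{t-1}{2}(\tau-\tau^*).\]
As in \cite{FY15}, $t=1$ is the Chern connection, $t=0$ is the first canonical connection and $t=-1$ is the Strominger-Bismut connection. Regard $\theta=\theta^ie_i$ as a $\ccc^7$-valued 1-form, and put
\[w=\theta+\bt,\qquad B=C_w,\qquad s=1-t.\]
By Proposition \ref{curv} we have $\tau=-2C_\theta$ and $\tau^*=2C_{\bt}$. Hence
\[\nabla^t=\nabla+sB.\]

We need the connection matrix of $\nabla$. For $\ccc^7$-valued 1-forms, write
\[(\alpha\times\beta)^k=\varphi_{ijk}\alpha^i\beta^j,\qquad\varphi(\alpha,\beta,\zeta)=\varphi_{ijk}\alpha^i\beta^j\zeta^k.\]
Both expressions are symmetric in their arguments, since 1-forms anticommute. Decompose the Maurer-Cartan form as
\[\mu=\gamma^{-1}\ud\gamma=A+1\wedge\theta+C_f,\]
where $A$ takes values in $\frg_2\otimes\ccc$ and $f$ in $\ccc^7$. The middle term is correct because $\ud z=\gamma\mu\cdot1=\gamma\theta$. We have $L_a=1\wedge a+C_a$ and $(\mu,L_i)=\theta^i+3f^i$. So by (\ref{sigma}), the condition $\sigma\mu=\mu$ gives
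\[A=\bar A,\qquad\theta=\bt-\tfrac12(\bt+3\bar f),\qquad\text{that is,}\quad f=\tfrac13(\theta-2\bt).\]
In the frame $\gamma e_i$ we have $D=\ud+A+C_f$, and thus
\begin{equation}\label{conn}
\nabla=D-C_\theta=\ud+A-\tfrac23B.
\end{equation}
Put $\ud_A=\ud+A$. Since $D$ is torsion-free,
\begin{equation}\label{struct}
\ud_A\theta=-f\times\theta=-\tfrac13\,\theta\times\theta+\tfrac23\,\theta\times\bt.
\end{equation}

Consider the real invariant 3-forms
\[\Phi_1=\varphi(\theta,\theta,\bt)+\varphi(\theta,\bt,\bt),\qquad\Phi_2=\varphi(\theta,\theta,\theta)+\varphi(\bt,\bt,\bt).\]
From (\ref{struct}) and its conjugate we get $\ud\omega=\ii\big(\varphi(\theta,\bt,\bt)-\varphi(\theta,\theta,\bt)\big)$. Therefore $\Phi_1=\ii(\pt-\bpt)\omega$, and
\begin{equation}\label{dphi1}
\ud\Phi_1=-2\ii\pt\bpt\omega.
\end{equation}
The operator $\ud_A$ preserves $\varphi$, so (\ref{struct}) and (\ref{psi}) also give
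\begin{equation}\label{dphi2}
(\ud\Phi_2)^{4,0}=-\langle\theta\times\theta,\theta\times\theta\rangle=-\psi_{ijkl}\theta^i\theta^j\theta^k\theta^l\neq0.
\end{equation}

\begin{prop}\label{line}
The curvature $R^t$ of $\nabla^t$ satisfies
\[\tr\,R^t\wedge R^t=4t(3t^2-1)\,\ii\pt\bpt\omega-2t(t-1)^2\,\ud\Phi_2.\]
\end{prop}
\begin{proof}
The Chern-Simons formula reads $\tr\,R^t\wedge R^t=\tr\,R\wedge R+\ud\Theta$, where
\[\Theta=2s\,\tr(B\wedge R)+s^2\,\tr(B\wedge\ud^\nabla B)+\tfrac23s^3\,\tr(B\wedge B\wedge B).\]
By (\ref{psi}) and Proposition \ref{ident},
\begin{gather*}
\tr(C_aC_b)=-6\langle a,b\rangle,\\
\tr(C_aC_bC_c)=\langle c\times e_i,e_k\times b\rangle\,\varphi(a,e_k,e_i)=(-1+4)\,\varphi(a,b,c).
\end{gather*}
The second formula gives
\[\tr(B\wedge B\wedge B)=3\varphi(w,w,w)=9\Phi_1+3\Phi_2.\]
By (\ref{Rmat}),
\[\tr(B\wedge R)=2\varphi_{akl}\psi_{ijkl}\,w^a\theta^i\bt{}^j=8\varphi(w,\theta,\bt)=8\Phi_1.\]
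By (\ref{conn}), $\ud^\nabla B=C_{\ud_Aw}-\frac43B\wedge B$. By (\ref{struct}),
\[\ud_Aw=-\tfrac13(\theta\times\theta+\bt\times\bt)+\tfrac43\,\theta\times\bt,\qquad w^k\wedge(\ud_Aw)^k=\Phi_1-\tfrac13\Phi_2.\]
Hence
\[\tr(B\wedge\ud^\nabla B)=-6\left(\Phi_1-\tfrac13\Phi_2\right)-\tfrac43(9\Phi_1+3\Phi_2)=-18\Phi_1-2\Phi_2.\]
Adding the three terms, we obtain
\[\Theta=(16s-18s^2+6s^3)\Phi_1+2s^2(s-1)\Phi_2.\]
Now use (\ref{dphi1}), the equality $\tr\,R\wedge R=8\ii\pt\bpt\omega$, and the identity
\[8-32s+36s^2-12s^3=4t(3t^2-1).\qedhere\]
\end{proof}

\begin{cor}
With the metric (\ref{metric}) and a flat bundle $E$, the connection $\nabla^t$ gives a solution of the Strominger system if and only if $t=1$.
\end{cor}
\begin{proof}
The left side of (\ref{ac}) is a nonzero $(2,2)$-form. If $t\notin\{0,1\}$, then $\tr\,R^t\wedge R^t$ has a nonzero $(4,0)$-part by (\ref{dphi2}). If $t=0$, it vanishes. The case $t=1$ is Theorem \ref{strom}.
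\end{proof}

\begin{rmk}
On $SL_2\ccc$ the picture is the opposite one: by \cite{FY15}, every $t$ other than $0$ and $1$ gives a solution for a suitable real $\alpha'$. There the analogue of $\Phi_2$ is the real part of the Cartan 3-form up to a constant, and it is closed by the Jacobi identity. Equation (\ref{dphi2}) records the failure of that identity for the octonionic cross product.
\end{rmk}

\section{Solutions with Non-flat Gauge Bundle}

Corollary \ref{hol} supplies non-flat gauge bundles directly on the compact manifold $X$. Let $\varrho$ be a nontrivial unitary representation of $SO(7)$, and let $E_\varrho$ be the vector bundle associated with the holonomy bundle of $\nabla$. Since $\so(7)$ is simple, there is a constant $\iota>0$ with
\[\tr\big(\varrho_*(Y)\varrho_*(Z)\big)=\iota\,\tr(YZ)\qquad\text{for all }Y,Z\in\so(7).\]
For example, $\iota=k$ for the sum of $k$ copies of $TX$, and $\iota=5$ for $\Lambda^2TX$.

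\begin{thm}
The bundle $E_\varrho$ is holomorphic, non-flat and Hermitian-Yang-Mills. Together with the metric (\ref{metric}) and the connection $\nabla^t$, it solves the Strominger system if and only if
\[t\in\{0,1\},\qquad\iota\neq t,\qquad\alpha'=\frac{1}{2(t-\iota)}.\]
\end{thm}
\begin{proof}
The induced unitary connection has curvature $F=\varrho_*(R)\neq0$, which is of type $(1,1)$. It therefore defines a holomorphic structure on $E_\varrho$, for which it is the Chern connection. By Theorem \ref{strom},
\[F\wedge\omega^6=0,\qquad\tr\,F\wedge F=8\iota\,\ii\pt\bpt\omega.\]
The $(4,0)$-part of (\ref{ac}) forces $t\in\{0,1\}$, by Proposition \ref{line} and (\ref{dphi2}). For these two values $\tr\,R^t\wedge R^t=8t\,\ii\pt\bpt\omega$, so (\ref{ac}) becomes $2\alpha'(t-\iota)=1$.
\end{proof}

\begin{rmk}
The standard representation has the smallest index among the nontrivial representations of $SO(7)$, so $\iota\geq1$ and these non-flat solutions have $\alpha'<0$. Among the invariant solutions found here, the physical sign occurs precisely for those of Theorem \ref{strom}.
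\end{rmk}

\begin{thebibliography}{ADM96}

\bibitem[ADM96]{ADM96} V. Apostolov, J. Davidov and O. Mu\v{s}karov, \emph{Compact self-dual Hermitian surfaces}, Trans. Amer. Math. Soc. 348 (1996), 3051--3063.

\bibitem[AGF14]{AGF14} B. Andreas and M. Garcia-Fernandez, \emph{Note on solutions of the Strominger system from unitary representations of cocompact lattices of $SL(2,\ccc)$}, Comm. Math. Phys. 332 (2014), 1381--1383.

\bibitem[Bal85]{Bal85} A. Balas, \emph{Compact Hermitian manifolds of constant holomorphic sectional curvature}, Math. Z. 189 (1985), 193--210.

\bibitem[BG85]{BG85} A. Balas and P. Gauduchon, \emph{Any Hermitian metric of constant non-positive (Hermitian) holomorphic sectional curvature on a compact complex surface is K\"ahler}, Math. Z. 190 (1985), 39--43.

\bibitem[BM13]{BM13} I. Biswas and A. Mukherjee, \emph{Solutions of Strominger system from unitary representations of cocompact lattices of $SL(2,\ccc)$}, Comm. Math. Phys. 322 (2013), 373--384.

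\bibitem[Boo58]{Boo58} W. M. Boothby, \emph{Hermitian manifolds with zero curvature}, Michigan Math. J. 5 (1958), 229--233.

\bibitem[Bor63]{Bor63} A. Borel, \emph{Compact Clifford-Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.

\bibitem[CCN21]{CCN21} H. Chen, L. Chen and X. Nie, \emph{Chern-Ricci curvatures, holomorphic sectional curvature and Hermitian metrics}, Sci. China Math. 64 (2021), 763--780.

\bibitem[CL26]{CL26} S. Chen and J. Li, \emph{Compact balanced threefolds and LCK manifolds with constant holomorphic sectional curvature}, arXiv:2608.05598.

\bibitem[CS26]{CS26} \'E. Cartan and J. A. Schouten, \emph{On Riemannian geometries admitting an absolute parallelism}, Proc. Akad. Wetensch. Amsterdam 29 (1926), 933--946.

\bibitem[CZ26]{CZ26} S. Chen and F. Zheng, \emph{Hermitian threefolds with constant holomorphic sectional curvature}, arXiv:2609.39282.

\bibitem[FHP21]{FHP21} T. Fei, Z. Huang and S. Picard, \emph{A construction of infinitely many solutions to the Strominger system}, J. Differential Geom. 117 (2021), 23--39.

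\bibitem[FuY08]{FuY08} J.-X. Fu and S.-T. Yau, \emph{The theory of superstring with flux on non-K\"ahler manifolds and the complex Monge-Amp\`ere equation}, J. Differential Geom. 78 (2008), 369--428.

\bibitem[FY15]{FY15} T. Fei and S.-T. Yau, \emph{Invariant solutions to the Strominger system on complex Lie groups and their quotients}, Comm. Math. Phys. 338 (2015), 1183--1195.

\bibitem[Gau97]{Gau97} P. Gauduchon, \emph{Hermitian connections and Dirac operators}, Boll. Un. Mat. Ital. B (7) 11 (1997), 257--288.

\bibitem[Har90]{Har90} F. R. Harvey, \emph{Spinors and Calibrations}, Academic Press, 1990.

\bibitem[Iva10]{Iva10} S. Ivanov, \emph{Heterotic supersymmetry, anomaly cancellation and equations of motion}, Phys. Lett. B 685 (2010), 190--196.

\bibitem[KY05]{KY05} T. Kobayashi and T. Yoshino, \emph{Compact Clifford-Klein forms of symmetric spaces---revisited}, Pure Appl. Math. Q. 1 (2005), 591--663.

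\bibitem[LY05]{LY05} J. Li and S.-T. Yau, \emph{The existence of supersymmetric string theory with torsion}, J. Differential Geom. 70 (2005), 143--181.

\bibitem[LZ22]{LZ22} Y. Li and F. Zheng, \emph{Complex nilmanifolds with constant holomorphic sectional curvature}, Proc. Amer. Math. Soc. 150 (2022), 319--326.

\bibitem[OUV17]{OUV17} A. Otal, L. Ugarte and R. Villacampa, \emph{Invariant solutions to the Strominger system and the heterotic equations of motion}, Nuclear Phys. B 920 (2017), 442--474.

\bibitem[Str86]{Str86} A. Strominger, \emph{Superstrings with torsion}, Nuclear Phys. B 274 (1986), 253--284.

\end{thebibliography}

\end{document}
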